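\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\bG{\mathbf{G}}
\def\bL{\mathbf{L}}
\def\bP{\mathbf{P}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cY{\mathcal{Y}}
\def\fg{\mathfrak{g}}
\def\fp{\mathfrak{p}}
\def\fc{\mathfrak{c}}
\def\la{\lambda}
\def\ecu{e_{\mathrm{cu}}}
\def\enc{e_{\mathrm{nc}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[On the Cuspidal Spectral Asymptotics of Locally Symmetric Spaces]{On the Cuspidal Spectral Asymptotics\\ of Locally Symmetric Spaces}
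\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the counting function $N(\la)$ of the cuspidal spectrum of the Laplacian on a homogeneous vector bundle over a locally symmetric manifold $\Gamma\backslash G/K$ of finite volume and dimension $d$. We show that $N(\la)$ obeys Weyl's law, with a power saving in the remainder, when $\Gamma$ is a congruence subgroup of any semisimple group without compact factors, or any irreducible lattice in rank at least two. This proves Sarnak's conjecture on the cuspidal spectrum. From above, the remainder is $O(\la^{d-1})$, with an extra logarithm only if $\mathrm{SL}_2$ over $\Q$ occurs as a factor.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper is concerned with the growth, as $\la\to+\infty$, of
\[
N(\la)=\#\{j\colon \la_j\le\la\},
\]
where $\la_1^2\le\la_2^2\le\dots$, $\la_j\ge0$, are the cuspidal eigenvalues, with multiplicities, of the Laplacian on a locally symmetric manifold of finite volume.

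Let $G$ be a connected linear semisimple Lie group without compact factors and $K$ a maximal compact subgroup. The symmetric space $S=G/K$ has dimension $d$ and carries the metric given by the Killing form. Let $\Gamma\subset G$ be a torsion-free lattice and $M=\Gamma\backslash S$. A finite-dimensional unitary representation $(\sigma,V)$ of $K$ defines a bundle $E$ over $S$ and over $M$, with a canonical connection. The sections over $M$ are the functions $\phi\colon\Gamma\backslash G\to V$ with $\phi(gk)=\sigma(k)^{-1}\phi(g)$. Such a section is \emph{cuspidal} if
\[
\int_{(\Gamma\cap U)\backslash U}\phi(ug)\,du=0
\]
whenever $U$ is the unipotent radical of a proper parabolic subgroup and $\Gamma\cap U$ is cocompact in $U$. The operator $\Delta=\nabla^*\nabla$ has discrete spectrum $\{\la_j^2\}$ on the cuspidal part of $L^2(M,E)$. Weyl's law for the cuspidal spectrum is the statement
\begin{equation}
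\label{eq:weyl}
N(\la)\sim c_\sigma\vol(M)\,\la^d,\qquad c_\sigma=(2\pi)^{-d}\,\omega_d\dim V,
\end{equation}
where $\omega_d$ is the volume of the unit ball of $\R^d$.

For compact $M$, formula \eqref{eq:weyl} holds with remainder $O(\la^{d-1})$ by the theorem of L.~H\"ormander \cite{Ho}. If $M$ has ends, the cuspidal eigenvalues are embedded in a continuous spectrum, and their existence is an arithmetic matter. A.~Selberg \cite{Se} proved \eqref{eq:weyl} for congruence subgroups of $\mathrm{SL}_2(\Z)$, whereas the work of R.~Phillips and P.~Sarnak \cite{PS} indicates that it fails for generic hyperbolic surfaces with cusps. P.~Sarnak \cite{Sa} conjectured that \eqref{eq:weyl} holds for congruence subgroups, and for irreducible lattices in rank greater than one; see \cite{LV,Mu1,Mu2} for these formulations.

H.~Donnelly \cite{Do} obtained in general the inequality
\[
N(\la)\le c_\sigma\vol(M)\,\la^d+o(\la^d).
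\]
Cases of the conjecture were then proved by I.~Efrat \cite{Ef} for Hilbert modular groups, A.~Reznikov \cite{Re} for congruence subgroups in real rank one, S.~D.~Miller \cite{Mi} for $\mathrm{SL}_3(\Z)$, and W.~M\"uller \cite{Mu1} for principal congruence subgroups of $\mathrm{SL}_n(\Z)$ and all $\sigma$. E.~Lindenstrauss and A.~Venkatesh \cite{LV} treated congruence subgroups of split adjoint groups over $\Q$, with $\sigma$ trivial, and A.~Maiti \cite{Mai} extended their theorem to all $\sigma$. Later, W.~M\"uller \cite{Mu3} proved the conjecture for congruence subgroups and all $\sigma$ under a hypothesis on automorphic $L$-functions, called property (L), which is known for many classical groups.

Remainder estimates are known in fewer cases. For $\sigma$ trivial and $\mathrm{SL}_n$, E.~Lapid and W.~M\"uller \cite{LM} obtained H\"ormander's remainder up to a power of $\log\la$. T.~Finis and J.~Matz \cite{FM} gave explicit remainders for split classical groups and $G_2$. The closest result to ours is due to T.~Finis and E.~Lapid \cite{FL}, who proved
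\[
N(\la)=c_\sigma\vol(M)\,\la^d+O(\la^{d-\delta}),\qquad\delta>0,
\]
for congruence subgroups of simply connected simple Chevalley groups over $\Q$, with $\sigma$ trivial.

Here we make no assumption on the $\Q$-form, on $L$-functions or on $\sigma$, and in higher rank we also allow lattices which are not congruence subgroups. Our result is the following

\begin{theorem}
\label{thm:main}
Suppose that one of the following conditions holds:
\begin{itemize}
\item[(a)] $G=\mathbf H(\R)^0$ for a connected semisimple $\Q$-group $\mathbf H$, and $\Gamma$ contains the intersection of $G$ with a congruence subgroup of $\mathbf H(\Q)$;
\item[(b)] $G$ has real rank at least two and $\Gamma$ is irreducible.
\end{itemize}
Then there is $\delta>0$ such that, for every $\sigma$, for a suitable $C>0$ and all $\la\ge2$,
\begin{equation}
\label{eq:main}
-C\la^{d-\delta}\le N(\la)-c_\sigma\vol(M)\,\la^d\le C\la^{d-1}\vartheta(\la).
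\end{equation}
Here $\vartheta(\la)=\log\la$ if, in case \textup{(a)}, $\mathbf H$ has a factor isogenous over $\Q$ to $\mathrm{SL}_2$, and $\vartheta(\la)=1$ otherwise.
\end{theorem}

\noindent
In particular \eqref{eq:weyl} holds, and Donnelly's $o(\la^d)$ is replaced by a remainder of H\"ormander's order. The theorem applies, for instance, to all isotropic forms of the exceptional groups over number fields, and to the noncongruence subgroups of $\mathrm{SL}_3(\Z[i])$. To our knowledge, even the leading term was not known in this generality. It also applies to the Hodge Laplacian on forms, which differs from $\Delta$ by a constant on each irreducible subbundle.

Two limitations should be stated. The exponent $\delta$ is small, so for the groups and the trivial bundle treated in \cite{FM,LM} our lower bound is weaker than the known one. Moreover, the conjecture is sometimes formulated with a second assertion, that the residual spectrum has lower order of growth (see \cite{Mu3}). We do not prove that assertion.

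The ends are handled with the idea used by S.~Coriasco and L.~Maniccia \cite{CM} for $SG$-operators on manifolds with ends. Where the frequency is large on the local scale, one runs the short-time wave equation and a Tauberian argument, with errors that are integrable along the end. The complementary region, which depends on $\la$, is estimated separately and gives a second remainder term. In our setting this determines the integral of the \emph{full} spectral function over the region where the cusp forms live, and it replaces Arthur's truncation.

It remains to show that the non-cuspidal spectrum contributes little to this integral. For this we use the observation of \cite{LV} that the archimedean and the $p$-adic parameters of an Eisenstein series are tied together, and the idea of \cite{FL} of amplifying this relation over many primes. Three further ingredients give the general case. First, we use ratios of neighbouring primes instead of single primes. This makes the real part of the infinitesimal character harmless; for a non-split group, or a non-trivial $\sigma$, it need not vanish even on the tempered spectrum. Second, an elementary bound valid for all invariant operators replaces the estimates of spherical functions. Third, we work on a finite central extension of the adelic group, which accounts for the noncongruence lattices.

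Section \ref{sec:ends} collects what we need on the geometry and the arithmetic of $M$. In Section \ref{sec:asy} we prove the upper bound in \eqref{eq:main} and reduce the lower bound to an estimate for the non-cuspidal spectral function. That estimate is established in Section \ref{sec:proof}. The proofs of some auxiliary statements are postponed to the Appendix.

\section{Locally symmetric manifolds with ends and their Hecke algebras}
\label{sec:ends}

By H\"ormander's theorem we may assume that $M$ is not compact. We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. The constants may depend on $G$, $\Gamma$ and $\sigma$, but never on $\la$, on a prime $p$, or on the parameters $H$ and $X$ below. We begin by putting both cases of Theorem \ref{thm:main} in a common form. The adeles and the finite adeles of $\Q$ are denoted by $\A$ and $\A_f$.

\begin{proposition}
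\label{prop:arith}
There are a simply connected semisimple $\Q$-group $\bG$, a finite covering $\bG(\R)\to G$, and a topological central extension
\[
1\to\cC\to\widehat G\to\bG(\A_f)\to1,\qquad n=|\cC|<\infty,
\]
with the following properties.
\begin{itemize}
\item[i)] $\bG(\Q)$ lifts to a dense subgroup of $\widehat G$.
\item[ii)] There is a compact open subgroup $K_f\subset\widehat G$, mapped isomorphically onto a product $\prod_pK_p$, such that $\Gamma'=\bG(\Q)\cap K_f$ is neat and is mapped isomorphically onto a subgroup of finite index of $\Gamma$.
\end{itemize}
\end{proposition}

\begin{proof}
In case (a), let $\bG$ be the simply connected cover of $\mathbf H$ and $\widehat G=\bG(\A_f)$. Then i) is strong approximation, and ii) holds for small $K_f$.

In case (b), the arithmeticity theorem \cite{Mar} gives $\bG$, together with a neat arithmetic subgroup $\Gamma_1$ mapped into $\Gamma$ with finite index. Since $\Gamma$ is irreducible and not cocompact, $\bG$ is the restriction of scalars of an isotropic, absolutely almost simple group over a number field. Let $\widehat G$ be the completion of $\bG(\Q)$ with respect to all arithmetic subgroups. For isotropic groups of real rank at least two, the congruence kernel $\cC$ is central and finite \cite{Ra1,Ra2,PR}; see also the survey \cite{PRa}. The closure of $\Gamma_1$ is compact and open, and meets $\bG(\Q)$ in $\Gamma_1$. It has an open subgroup meeting $\cC$ trivially, whose image contains an open product $\prod K_p$. We take for $K_f$ the corresponding subgroup.
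\end{proof}

\noindent
From now on $G$ stands for $\bG(\R)$, and $K$, $\sigma$ are pulled back to it. We set $M'=\Gamma'\backslash S$, a finite cover of $M$, and write $\fg=\mathfrak k\oplus\fp$ for the Cartan decomposition. The parabolic subgroups in the definition of cuspidality are those defined over $\Q$.

The ends are described by reduction theory \cite{Bo}. Fix a minimal parabolic $\Q$-subgroup, with real points $U_0L_0$, where $U_0$ is the unipotent radical. Let $A\subset L_0$ be the identity component of the real points of the maximal $\Q$-split torus, and $\ell=\dim A\ge1$. We may assume that $L_0$ is stable under the Cartan involution. Let $\beta_1,\dots,\beta_m$ be the roots of $A$ in $U_0$, \emph{repeated according to multiplicity}. The letter $\alpha$ always denotes one of the $\ell$ simple roots, and $U_\alpha$ is the unipotent radical of the corresponding maximal parabolic subgroup. The roots in $U_\alpha$ are those which contain $\alpha$.

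There are a finite set $F\subset\bG(\Q)$, a compact set $\omega\subset U_0L_0$ and $t_0>0$ such that
\[
G=\Gamma'F\,\omega\,\{a\in A\colon a^\alpha\ge t_0\text{ for all }\alpha\}\,K.
\]
Moreover, for any choice of $F$, $\omega$ and $t_0$, the map from $F\omega\{a^\alpha\ge t_0\}K$ to $\Gamma'\backslash G$ has fibres of bounded cardinality (the Siegel property). For $a\in A$ such that all the numbers $\log_2(a^\alpha/t_0)$ are non-negative integers, we define the \emph{cell} $\fc(a)$ and its \emph{height} $h(a)$ by
\[
\fc(a)=F\omega\,a\,\{a_1\in A\colon1\le a_1^\alpha\le2\text{ for all }\alpha\}\,K/K\subset S,\qquad h(a)=\max_\alpha a^\alpha.
\]
Let $S(H)$ be the union of the cells of height at most $H$, and let $M(H)$, $M'(H)$ be its images in $M$, $M'$. Finally, let $r(x)$ be the minimum of $1$ and the injectivity radius of $M$ at $x$. The next two lemmas are proved in the Appendix.

\begin{lemma}
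\label{lem:cells}
Uniformly in $a$ and $\la\ge1$:
\begin{itemize}
\item[i)] $\vol\fc(a)\lesssim\prod_ia^{-\beta_i}$, and $\vol(M\setminus M(H))\lesssim H^{-1/2}$ for $H\ge2$;
\item[ii)] $r(x)\gtrsim\min_ia^{-\beta_i}$ on the image of $\fc(a)$;
\item[iii)] $\fc(a)$ is covered by $O\big(\la^d\prod_i(a^{-\beta_i}+\la^{-1})\big)$ balls of radius $1/\la$.
\end{itemize}
\end{lemma}

\begin{lemma}
\label{lem:tail}
If $\phi$ is a normalised cuspidal eigensection with eigenvalue at most $\la^2$, $\la\ge1$, then $\int_{M\setminus M(H)}|\phi|^2\lesssim\la^2H^{-2}$ for $H\ge2$.
\end{lemma}

We turn to the Hecke algebras. The group $\widetilde G=G\times\widehat G$ is a finite central cover of $\bG(\A)$ which contains $\bG(\Q)$, and Proposition \ref{prop:arith} gives
\begin{equation}
\label{eq:adelic}
L^2(M',E)=\big(L^2(\bG(\Q)\backslash\widetilde G)\otimes V\big)^{K\times K_f}.
\end{equation}
Fix a character $\varepsilon$ of $\cC$. A reader interested only in case (a) may take $\cC$ trivial throughout. Let $N_0$ be a sufficiently divisible multiple of $2n$, and let $\cP$ be the set of primes $p\equiv1\bmod N_0$ such that $\bG$ splits over $\Q_p$. By Chebotarev's theorem $\cP$ has positive natural density. For $p\in\cP$ the group $K_p$ is hyperspecial, and we identify it with its lift in $K_f$.

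Let $\widetilde G_p\subset\widehat G$ be the preimage of $\bG(\Q_p)$. It commutes with the preimage of the product of the other local factors, because $\bG(\Q_p)$ is perfect. Let $\cH_p$ be the $*$-algebra of compactly supported, $K_p$-bi-invariant functions on $\widetilde G_p$ which transform under $\cC$ by $\varepsilon^{-1}$. Convolution and the norm $\|\cdot\|_2$ are defined by integration over $\bG(\Q_p)$, with $\vol K_p=1$. Thus
\begin{equation}
\label{eq:l2}
(f^**f)(1)=\|f\|_2^2,\qquad\sup|f|\le\|f\|_2.
\end{equation}

Let $T_p$ be a split maximal torus over $\Z_p$, and $B=T_pU$ a Borel subgroup. The group $U(\Q_p)$ lifts canonically to $\widetilde G_p$. The Satake transform
\[
\cS f(t)=\delta_B(t)^{1/2}\int_{U(\Q_p)}f(tu)\,du
\]
is an isomorphism of $*$-algebras from $\cH_p$ onto the Weyl group invariants in the analogous algebra for $T_p$, which is commutative. The same holds with a Levi subgroup in place of $\bG$. For covers this is proved in \cite{McN}; the result applies because the central extensions of a split simply connected group are those given by Hilbert symbols \cite{Moo,Mat}.

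Let $W$ be the absolute Weyl group of $\bG$, and let $\cY$ be $2n$ times its absolute cocharacter lattice, which we identify with that of $T_p$. For $\mu=2n\mu'\in\cY$, let $t_p(\mu)$ be the $2n$-th power of any lift of $\mu'(p)$ to $\widetilde G_p$. Since commutators of lifts of commuting elements lie in $\cC$, the map $t_p$ is a well-defined, $W$-equivariant homomorphism into the centre of the preimage of $T_p(\Q_p)$. We identify $e^\mu\in\C[\cY]$ with the element of the algebra of $T_p$ which is supported on $\cC\,t_p(\mu)T_p(\Z_p)$ and equals $1$ at $t_p(\mu)$. Inverting $\cS$, we get a $*$-homomorphism
\[
\C[\cY]^W\to\cH_p,\qquad\Phi\mapsto\Phi_p,\qquad\text{where }(e^\mu)^*=e^{-\mu}.
\]
We fix a $\Q$-basis of the Lie algebra of $\bG$ and regard $\Ad g$ as a matrix. The following lemma is also proved in the Appendix.

\begin{lemma}
\label{lem:satake}
Let $\mathcal V\subset\C[\cY]^W$ be a finite-dimensional subspace, with any norm. Then $\|\Phi_p\|_2\asymp\|\Phi\|$, uniformly in $\Phi\in\mathcal V$ and $p\in\cP$. There is an integer $k$, depending only on $\mathcal V$, such that $p^k\Ad g$ has entries in $\Z_p$ for all $g$ in the support of $\Phi_p$.
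\end{lemma}

At the real place, put $\mathfrak h=\cY\otimes\R$. An irreducible admissible representation $\pi$ of $G$ has an infinitesimal character $\Lambda_\pi\in\mathfrak h_\C^*/W$. If $\pi$ is unitary and $(\pi\otimes V)^K\ne0$, then
\begin{equation}
\label{eq:re}
|\operatorname{Re}\Lambda_\pi|\le R_\sigma,
\end{equation}
with $R_\sigma$ independent of $\pi$. Indeed, by the Langlands classification \cite{Kn}, $\Lambda_\pi$ is the sum of the parameter of a discrete series representation of a Levi subgroup and a continuous parameter. The former ranges over a finite set for fixed $\sigma$. The latter has bounded real part, because the matrix coefficients of $\pi$ are bounded.

We shall use J.~Arthur's multiplier theorem \cite[Theorem III.4.2]{Ar} in the following form.

\begin{theorem}
\label{thm:arthur}
Let $u(\Lambda)=\int e^{\langle\Lambda,Z\rangle}d\gamma(Z)$, where $\gamma$ is a $W$-invariant, compactly supported distribution on $\mathfrak h$. For every bi-$K$-finite $f\in C_0^\infty(G)$ there is a unique bi-$K$-finite $f_u\in C_0^\infty(G)$ such that $\pi(f_u)=u(\Lambda_\pi)\pi(f)$ for all irreducible admissible $\pi$. If the supports of $f$ and $\gamma$ stay in fixed compact sets, then so does the support of $f_u$.
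\end{theorem}

\section{Spectral asymptotics along the ends}
\label{sec:asy}

Let $e(x,\la)$ be the trace of the value at $(x,x)$ of the kernel of the spectral projector $\mathbf 1_{[0,\la]}(\sqrt\Delta)$ on $L^2(M,E)$. The cuspidal subspace and its orthogonal complement give a decomposition into non-negative terms,
\[
e=\ecu+\enc,\qquad N(\la)=\int_M\ecu(x,\la)\,dx.
\]
In this section we determine the integral of $e$ over $M(\la^2)$. We need a version of the Fourier Tauberian theorem which keeps track of the length of the time interval. Its proof is recalled in the Appendix.

\begin{theorem}
\label{thm:taub}
Let $\nu$, $\nu_0$ be even, positive, tempered measures on $\R$, and $0<r\le1$. Assume that
\begin{itemize}
\item[i)] $\nu_0([-\la,\la])=c\la^d+O((1+\la)^{d-1})$ for $\la\ge0$;
\item[ii)] the Fourier transforms of $\nu$ and $\nu_0$ agree on $(-r,r)$.
\end{itemize}
Then $|\nu([-\la,\la])-c\la^d|\le Cr^{-1}\la^{d-1}$ for $\la\ge1/r$, where $C$ depends only on $\nu_0$.
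\end{theorem}

\begin{lemma}
\label{lem:local}
Let $\la\ge1$.
\begin{itemize}
\item[i)] If $\la\,r(x)\ge1$, then $|e(x,\la)-c_\sigma\la^d|\lesssim\la^{d-1}/r(x)$.
\item[ii)] For every ball $B\subset M$ of radius $1/\la$, we have $\int_Be(x,\la)\,dx\lesssim1$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $e_S(\la)$ analogous to $e$ on $S$ does not depend on the point. H\"ormander's theorem \cite{Ho}, which is local, gives
\begin{equation}
\label{eq:eS}
e_S(\la)=c_\sigma\la^d+O((1+\la)^{d-1}).
\end{equation}
Let $\nu$, $\nu_0$ be the even measures which give to $[-\la,\la]$ the masses $e(x,\la)$ and $e_S(\la)$. Their Fourier transforms are the traces on the diagonal of the kernels of $\cos(t\sqrt\Delta)$ on $M$ and on $S$. By finite propagation speed these agree for $|t|<r(x)$. Theorem \ref{thm:taub} now gives i).

For ii), we use the domination of $e^{-t\Delta}$ by the scalar heat semigroup \cite{HSU} and the Li--Yau bound \cite{LY}, at time $t=\la^{-2}$. They give $e(x,\la)\lesssim1/\vol B(x,1/\la)$. By volume doubling, $\vol B(x,1/\la)\gtrsim\vol B$ for $x\in B$.
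\end{proof}

\noindent
The two parts of the lemma are used in two complementary regions of the ends.

\begin{proposition}
\label{prop:total}
For $\la\ge2$,
\[
\int_{M(\la^2)}|e(x,\la)-c_\sigma\la^d|\,dx\lesssim\la^{d-1}\vartheta(\la).
\]
\end{proposition}

\begin{proof}
Consider a cell $\fc(a)$, and choose $i_0$ for which $a^{\beta_{i_0}}$ is largest. We claim that the integral over the image of $\fc(a)$ is
\begin{equation}
\label{eq:cell}
\lesssim\la^{d-1}\,\Pi(a),\qquad\Pi(a)=\prod_{i\ne i_0}(a^{-\beta_i}+\la^{-1}).
\end{equation}
If $\la\ge Ca^{\beta_{i_0}}$, with $C$ large, Lemma \ref{lem:cells}~ii) allows us to apply Lemma \ref{lem:local}~i) on the whole cell. The integral is then $\lesssim\la^{d-1}a^{\beta_{i_0}}\prod_ia^{-\beta_i}$. Otherwise $a^{-\beta_{i_0}}\lesssim\la^{-1}$, and the cell is covered by $O(\la^{d-1}\Pi(a))$ balls of radius $1/\la$. On each of them both $e$ and $\la^d$ have bounded integral. This proves \eqref{eq:cell}.

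All the factors of $\Pi(a)$ are bounded. Choose $\alpha$ with $a^\alpha=h(a)$. If $\dim U_\alpha\ge2$, then $U_\alpha$ contains a root $\beta_i$ with $i\ne i_0$, so that $\Pi(a)\lesssim h(a)^{-1}+\la^{-1}$. There are $O((1+j)^{\ell-1})$ cells of height $2^jt_0$. Hence the sum of $\Pi(a)$ over these cells, up to height $\la^2$, is bounded.

If $\dim U_\alpha=1$, the corresponding flag variety is a curve, so $\alpha$ belongs to a factor $\mathrm{SL}_2$ of $\bG$ and $\vartheta(\la)=\log\la$. For $\ell=1$ there are $O(\log\la)$ cells in all. For $\ell\ge2$, let $h'(a)$ be the second largest of the values of the simple roots at $a$. At least one of the two corresponding simple roots occurs in $\Pi(a)$, so $\Pi(a)\lesssim h'(a)^{-1}+\la^{-1}$. The sum of this quantity over all the cells of height at most $\la^2$ is $O(\log\la)$.
\end{proof}

By Lemma \ref{lem:tail}, $(1-C\la^{-2})N(\la)\le\int_{M(\la^2)}\ecu$. Since $\ecu\le e$, we obtain the upper bound
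\begin{equation}
\label{eq:upper}
N(\la)\le c_\sigma\vol(M)\,\la^d+O(\la^{d-1}\vartheta(\la)).
\end{equation}
In the other direction, for $2\le H\le\la^2$, Proposition \ref{prop:total} and Lemma \ref{lem:cells}~i) give
\begin{equation}
\label{eq:lower}
N(\la)\ge c_\sigma\vol(M)\,\la^d-O(\la^dH^{-1/2}+\la^{d-1}\log\la)-I(\la,H),
\end{equation}
where
\[
I(\la,H)=\int_{M(H)}\enc(x,\la)\,dx.
\]

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

By \eqref{eq:upper} and \eqref{eq:lower}, what is left is an estimate of $I(\la,H)$. Below, $\kappa$ denotes positive exponents which depend only on $\bG$ and $n$, and may change from line to line.

\begin{proposition}
\label{prop:I}
For $\la,H\ge2$ and all sufficiently large $X$,
\[
I(\la,H)\lesssim\la^d\,\frac{\log X}{X}+(XH)^\kappa\la^{d-\frac12}.
\]
\end{proposition}

\noindent
It is enough to prove this for $M'$. Indeed, summation over the fibres of $M'\to M$ preserves cuspidality. Its adjoint, the pull-back, therefore preserves orthogonality to the cusp forms. So $\enc$ for $M$ is at most the degree of the cover times $\enc$ for $M'$. We assume from now on that $M=M'$, and use \eqref{eq:adelic}.

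The space \eqref{eq:adelic} and its non-cuspidal part split according to the characters of $\cC$, and we treat one character $\varepsilon$ at a time. Call an irreducible unitary representation $\pi$ of $\widetilde G$ \emph{relevant} if $\cC$ acts on it by $\varepsilon$ and $(\pi\otimes V)^{K\times K_f}\ne0$. For $p\in\cP$, the algebra $\cH_p$ acts on $\pi^{K_p}$ by scalars. So there is a homomorphism $\zeta_p\colon\cY\to\C^\times$ such that $\Phi_p$ acts by $\Phi(\zeta_p)$ for all $\Phi\in\C[\cY]^W$.

For each $\alpha$, fix a non-trivial $\Q$-cocharacter $\varpi_\alpha$ of the centre of the Levi factor of the corresponding maximal parabolic subgroup. Let $\cO_\alpha\subset\cY$ be the $W$-orbit determined by $2n\varpi_\alpha$. The next lemma is the observation of \cite{LV}, in the form we need.

\begin{lemma}
\label{lem:eis}
Let $N_0$ be sufficiently divisible. For almost every relevant $\pi$ in the decomposition of the orthogonal complement of the cusp forms in $L^2(\bG(\Q)\backslash\widetilde G)$, there are $\alpha$ and $s\in\C$ such that
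\[
s\in\{\langle\Lambda_\pi,\mu\rangle\colon\mu\in\cO_\alpha\},\qquad p^{-s}\in\{\zeta_p(\mu)\colon\mu\in\cO_\alpha\}\quad\text{for all }p\in\cP.
\]
\end{lemma}

\begin{proof}
We use Langlands' spectral decomposition, which is proved in \cite{MW} for all finite central covers that split over $\bG(\Q)$. It shows that almost every such $\pi$, residual or not, is a subquotient of a normalised induced representation $\operatorname{Ind}_\bP\pi'$. Here $\bP$ is a proper standard parabolic $\Q$-subgroup with Levi factor $\bL$, and $\pi'$ is an irreducible automorphic representation, not necessarily unitary, of the preimage $\widetilde L$ of $\bL(\A)$.

Some $\varpi=\varpi_\alpha$ is central in $\bL$. For $x\in\A^\times$, let $t(x)$ be the $2n$-th power of a lift of $\varpi(x)$. Then $t$ is a continuous homomorphism into the centre of $\widetilde L$, and $t(\Q^\times)\subset\bL(\Q)$. Hence $\pi'(t(x))=\chi(x)$ for a character $\chi$ of $\A^\times/\Q^\times$. Define $s$ by $\chi(x)=x^s$ for positive real $x$. The parameter $\Lambda_\pi$ is represented by the infinitesimal character of $\pi'$, whose value at $2n\varpi$ is $s$. This is the first assertion.

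The quotient $\bP(\A_f)\backslash\bG(\A_f)$ is compact. So a non-zero $K_f$-fixed vector of $\operatorname{Ind}_\bP\pi'$ is non-zero at a point whose finite component $g$ lies in a fixed compact set. If $N_0$ is sufficiently divisible, independently of $\pi$, then $g^{-1}t(x)g\in K_f$ for all such $g$ and all $x\in\widehat\Z^\times$ with $x\equiv1\bmod N_0$. Therefore $\chi(x)=1$ for these $x$. Evaluating $\chi$ at the rational number $p\in\cP$, we get $\chi_p(p)=p^{-s}$.

Finally, take $T_p\subset\bL$ and consider
\[
\Theta(z)=\prod_{\mu\in\cO_\alpha}(z-e^\mu)\in\C[\cY]^W[z].
\]
The Satake transform of $\cH_p$ factors through the spherical Hecke algebra of $\widetilde L$ at $p$, and so does the action of $\cH_p$ on $(\operatorname{Ind}_\bP\pi')^{K_p}$. The central element $t_p(2n\varpi)$ defines an element of the latter algebra which acts by $p^{-s}$ and has Satake transform $e^{2n\varpi}$. This is a root of $\Theta$, and the Satake transform for $\bL$ is injective. Hence $\Theta(p^{-s})_p$ annihilates $\pi^{K_p}$, which is the second assertion.
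\end{proof}

We now construct the amplifier. Let $\eta>0$ be a small constant, to be fixed in the next proof. For large $X$, choose $J\asymp X/\log X$ disjoint pairs $(p_j,q_j)$ of distinct primes in $\cP\cap[X,(1+\eta)X]$, and put $z_j=q_j/p_j$. Let $\cH$ be the tensor product of the algebras $\cH_p$ over these $2J$ primes. For each $\alpha$ define
\[
R(z)=\prod_{\mu,\mu'\in\cO_\alpha}(z-e^\mu\otimes e^{-\mu'}),\qquad R^\dagger(z)=\prod_{\mu,\mu'\in\cO_\alpha}(z^{-1}-e^{-\mu}\otimes e^{\mu'}).
\]
These are Laurent polynomials in $z$ with coefficients in $\C[\cY]^W\otimes\C[\cY]^W$. Let $h_j(z)\in\cH_{p_j}\otimes\cH_{q_j}$ be the image of $R^\dagger(z)R(z)$, and let $c_j(z)$ be its value at the identity. For $1\le l\le|\cO_\alpha|$, set
\[
Q_\alpha(s)=\frac1J\sum_{j=1}^J\big(c_j(z_j^s)\,\mathbf 1-h_j(z_j^s)\big)\in\cH,\qquad B_{\alpha,l}(\Lambda)=\sum_{\mu\in\cO_\alpha}Q_\alpha(\langle\Lambda,\mu\rangle)^l\in\cH.
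\]
The function $B_{\alpha,l}$ is $W$-invariant in $\Lambda$. For relevant $\pi$, let $B_{\alpha,l}(\pi)$ be the scalar by which $B_{\alpha,l}(\Lambda_\pi)$ acts on $\pi^{K_f}$.

\begin{lemma}
\label{lem:amp}
If $\eta$ is small enough, then
\begin{itemize}
\item[i)] $\sum_{\alpha,l}|B_{\alpha,l}(\pi)|^2\gtrsim1$ for every $\pi$ satisfying the conclusion of Lemma \ref{lem:eis};
\item[ii)] $\|B_{\alpha,l}(\Lambda)\|_2^2\lesssim1/J$ whenever $|\operatorname{Re}\Lambda|\le R_\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
For $|z|=1$ we have $R^\dagger(z)=R(z)^*$. Also $R(z)\ne0$, since it is a product of non-zero elements of an integral domain. By \eqref{eq:l2}, Lemma \ref{lem:satake} and compactness, $c_j(z)\ge2c$ on the unit circle, with $c>0$ independent of the primes. By the same lemma, the $c_j$ are Laurent polynomials of bounded degree with bounded coefficients. So $\operatorname{Re}c_j(z)\ge c$ on a fixed annulus around the unit circle. If $s=\langle\Lambda,\mu\rangle$, with $|\operatorname{Re}\Lambda|\le R_\sigma$ and $\mu\in\cO_\alpha$, then $\log|z_j^s|=O(\eta)$. We choose $\eta$ so that all these points $z_j^s$ lie in the annulus.

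Let $\alpha$ and $s$ be given by Lemma \ref{lem:eis}. For each $j$ there are $\mu,\mu'\in\cO_\alpha$ with $\zeta_{p_j}(\mu)\zeta_{q_j}(\mu')^{-1}=z_j^s$. Thus $h_j(z_j^s)$ acts on $\pi^{K_f}$ by zero, and, in view of \eqref{eq:re}, $Q_\alpha(s)$ acts by a number with real part at least $c$. Now the $B_{\alpha,l}(\pi)$ are the first $|\cO_\alpha|$ power sums of $|\cO_\alpha|$ numbers, and this number is one of them. If the power sums were all small, Newton's identities would make all the elementary symmetric functions small, and hence also the numbers themselves. This proves i).

For ii), write $Q_\alpha(s)=J^{-1}\sum_ja_j$, where $a_j\in\cH_{p_j}\otimes\cH_{q_j}$ and $a_j(1)=a_j^*(1)=0$. Expand
\[
\|Q_\alpha(s)^l\|_2^2=\big((Q_\alpha(s)^*)^l\,Q_\alpha(s)^l\big)(1)
\]
as $J^{-2l}$ times a sum of $J^{2l}$ terms. Each term is bounded, by Lemma \ref{lem:satake}. Evaluation at the identity is multiplicative over distinct primes, so a term vanishes if some index $j$ occurs in it exactly once. Only $O(J^l)$ terms remain.
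\end{proof}

Next we localise the frequency. Fix a real, even function $\psi\in\mathcal S(\R)$, with $\psi\ge1$ on $[-1,1]$ and with Fourier transform supported in $[-1,1]$, and put $\Psi=\psi(\sqrt\Delta/\la)$. By finite propagation speed and \eqref{eq:eS}, the kernel $k_\la$ of $\Psi$ on $S$ satisfies
\begin{equation}
\label{eq:kla}
k_\la(x,y)=0\ \text{ for }\dist(x,y)>1/\la,\qquad\int_S|k_\la(x,y)|^2\,dy\lesssim\la^d,
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm.

\begin{lemma}
\label{lem:decay}
Let $\mathcal U$ be a bounded operator on $L^2(S,E)$ which commutes with $G$. The kernel $k$ of $\Psi\,\mathcal U\,\Psi$ satisfies
\[
|k(x,y)|\lesssim\|\mathcal U\|\,\la^d\,(1+\la\dist(x,y))^{-1/2}.
\]
\end{lemma}

\begin{proof}
Fix $y$ and let $v=\mathcal U k_\la(\cdot,y)$, so that $k(x,y)=\int k_\la(x,z)v(z)\,dz$. By \eqref{eq:kla},
\[
|k(x,y)|^2\lesssim\la^d\int_{B(x,1/\la)}|v|^2,\qquad\int_S|v|^2\lesssim\|\mathcal U\|^2\la^d.
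\]
The function $|v|$ is invariant under the stabiliser of $y$. The orbit of $x$ under this group is connected. It has diameter at least $\dist(x,y)$, because $K$-orbits in $\fp$ have barycentre $0$ and the exponential map does not decrease distances. So it contains $\gtrsim1+\la\dist(x,y)$ points at mutual distance at least $2/\la$. The balls of radius $1/\la$ around these points are disjoint, and $|v|^2$ has the same integral over each of them.
\end{proof}

\begin{lemma}
\label{lem:disp}
Let $\gamma\in G$, $0<\theta\le1$, and let $\Omega\subset S$ be a ball of radius $1/2$ such that $\|\Ad(g^{-1}\gamma g)-1\|\ge\theta$ whenever $gK\in\Omega$. Then
\[
\int_\Omega(1+\la\dist(x,\gamma x))^{-1/2}\,dx\lesssim(\theta\la)^{-1/2}.
\]
\end{lemma}

\begin{proof}
It is enough to show that $\Omega_\epsilon=\{x\in\Omega\colon\dist(x,\gamma x)\le\epsilon\}$ has volume $O(\epsilon/\theta)$, and we may assume that $\epsilon/\theta$ is small. Let $gK\in\Omega_\epsilon$, and write $g^{-1}\gamma g=\exp(Z)k$, with $k\in K$, $Z\in\fp$, $|Z|\le\epsilon$. Then $\|\Ad k-1\|\ge\theta/2$. Since $G$ has no compact factors, $\fg=\fp+[\fp,\fp]$, and so the restriction of $\Ad k-1$ to $\fp$ has norm $\gtrsim\theta$. Any point of $\Omega_\epsilon$ has the form $g\exp(v)K$, with $v\in\fp$, $|v|\le1$, and
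\[
|\Ad(k)v-v|\le\dist(k\exp(v)K,\exp(v)K)\lesssim\epsilon.
\]
This confines $v$ to a slab of width $O(\epsilon/\theta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:I}]
Expanding the $l$-th power, we write
\begin{equation}
\label{eq:expand}
B_{\alpha,l}(\Lambda)=J^{-l}\sum_iu_i(\Lambda)\,b_i,\qquad u_i(\Lambda)=\sum_{\mu\in\cO_\alpha}e^{\tau_i\langle\Lambda,\mu\rangle}.
\end{equation}
The first sum has $O(J^l)$ terms, and the $\tau_i$ are real and bounded. Each $b_i\in\cH$ is a product of $l$ coefficients of the Laurent polynomials $c_j\mathbf 1-h_j$. We regard the elements of $\cH$ as $K_f$-bi-invariant functions on $\widehat G$.

The operator $\Psi$ is right convolution by a smooth, compactly supported function $G\to\operatorname{End}V$ with bi-$K$-finite entries. Apply Theorem \ref{thm:arthur} to these entries and to the multipliers $u_i$. By \eqref{eq:expand}, we obtain a compactly supported function $f_{\alpha,l}\colon\widetilde G\to\operatorname{End}V$ which acts on $(\pi\otimes V)^{K\times K_f}$ as $B_{\alpha,l}(\pi)\Psi$ for every relevant $\pi$. It acts by zero if $\cC$ acts by a character other than $\varepsilon$.

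Let $f=\sum_{\alpha,l}f_{\alpha,l}^**f_{\alpha,l}$, and let $D$ be the corresponding operator on $L^2(M,E)$. It is non-negative and preserves the cuspidal subspace. By Lemmas \ref{lem:eis} and \ref{lem:amp}~i), it dominates a fixed positive multiple of the non-cuspidal $\varepsilon$-component of $\mathbf 1_{[0,\la]}(\sqrt\Delta)$. Both operators have continuous kernels, so the inequality passes to the diagonal. The $\varepsilon$-component of $\enc$ thus satisfies
\begin{equation}
\label{eq:pretrace}
\enc^\varepsilon(gK,\la)\lesssim\sum_{\gamma\in\bG(\Q)}|\tr f(g^{-1}\gamma g,\gamma)|,\qquad g\in G.
\end{equation}

\emph{Central terms.} There are finitely many central $\gamma$. Since $\tr f$ is positive definite, each contributes at most $\tr f(1)$. Let $\nu_{\mathrm{Pl}}$ be the Plancherel measure of $L^2(S,E)$, viewed as a measure in the joint spectrum $(\Lambda,\xi)$ of the infinitesimal character and of $\sqrt\Delta$. It is carried by unitary representations, so \eqref{eq:re} holds almost everywhere. By Lemma \ref{lem:amp}~ii) and \eqref{eq:eS},
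\begin{equation}
\label{eq:central}
\tr f(1)=\sum_{\alpha,l}\int\|B_{\alpha,l}(\Lambda)\|_2^2\,\psi(\xi/\la)^2\,d\nu_{\mathrm{Pl}}\lesssim\frac1J\int\psi(\xi/\la)^2\,de_S(\xi)\lesssim\frac{\la^d}J.
\end{equation}
As $M$ has finite volume, the integral of these terms over $M(H)$ is $O(\la^d/J)$.

\emph{Non-central terms.} By \eqref{eq:expand}, $f$ is a linear combination of functions $k\otimes b$, and the sum of the moduli of the coefficients is bounded. Here $k$ is the kernel of $\Psi\,\mathcal U\,\Psi$, where $\mathcal U$ is multiplication by $\overline{u_i}u_{i'}$ in the Plancherel decomposition. We have $\|\mathcal U\|\lesssim1$ by \eqref{eq:re}, and $k$ is supported in a fixed compact set by Theorem \ref{thm:arthur}. The function $b=b_i^**b_{i'}$ involves a bounded number of primes of size $O(X)$. By Lemma \ref{lem:satake} and \eqref{eq:l2}, it is bounded, and $b(\gamma)\ne0$ implies that the entries of $\Ad\gamma$ have a common denominator $O(X^\kappa)$.

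By Lemma \ref{lem:cells}~iii), $S(H)$ is covered by $O(H)$ balls $\Omega$ of radius $1/2$ which meet it. For $gK\in\Omega$ we have $\|\Ad g^{\pm1}\|\lesssim H^\kappa$. Therefore, if $k(g^{-1}\gamma g)b(\gamma)\ne0$, then $\|\Ad\gamma\|\lesssim H^\kappa$. Since $\Ad$ has finite kernel, this leaves $O((XH)^\kappa)$ elements $\gamma$. If such a $\gamma$ is not central, then $\Ad\gamma-1$ is a non-zero rational matrix with denominator $O(X^\kappa)$, whence
\[
\|\Ad(g^{-1}\gamma g)-1\|\gtrsim(XH)^{-\kappa},\qquad gK\in\Omega.
\]
By Lemmas \ref{lem:decay} and \ref{lem:disp}, the integral over $S(H)$ of all the non-central terms of \eqref{eq:pretrace} is $O((XH)^\kappa\la^{d-1/2})$. We add \eqref{eq:central} and sum over the $n$ characters $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is \eqref{eq:upper}. We may assume $\kappa\ge1$ in Proposition \ref{prop:I}. For large $\la$, take $X=H=\la^{1/(8\kappa)}$. Then
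\[
I(\la,H)\lesssim\la^{d-\frac1{8\kappa}}\log\la+\la^{d-\frac14},
\]
and \eqref{eq:lower} gives the lower bound with $\delta=1/(16\kappa)$, which does not depend on $\sigma$.
\end{proof}

\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{subsection}{0}

We give here the proofs postponed in Sections \ref{sec:ends} and \ref{sec:asy}. The arguments are classical; what matters for us is their uniformity.

\subsection{The geometry of the cells}

\begin{proof}[Proof of Lemma \ref{lem:cells}]
Choose compact sets $\omega_U\subset U_0$, $\omega_L\subset L_0$ with $\omega\subset\omega_U\omega_L$. For $\gamma_0\in F$, the isometry $(\gamma_0a)^{-1}$ maps the corresponding part of $\fc(a)$ into $(a^{-1}\omega_Ua)\,\omega_L'K/K$, where $\omega_L'\subset L_0$ is a fixed compact set. Now $S$ is diffeomorphic to $U_0\times L_0K/K$, and the second factor has dimension $d-m$. In exponential coordinates, $a^{-1}\omega_Ua$ lies in a box with bounded sides $O(a^{-\beta_i})$. This gives the volume of the cell, as well as a covering by $O\big(\la^{d-m}\prod_i(1+\la a^{-\beta_i})\big)$ balls of radius $1/\la$. Since $\prod_ia^{-\beta_i}\lesssim h(a)^{-1}$, and there are $O((1+j)^{\ell-1})$ cells of height $2^jt_0$, we have proved i) and iii).

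For ii) we may replace $\Gamma$ by $\Gamma'$, because every non-trivial element of $\Gamma$ has a non-trivial power, with bounded exponent, in the image of $\Gamma'$. Let $g=\gamma_0g_1$, with $\gamma_0\in F$, represent a point of $\fc(a)$, so that $\|\Ad g_1\|\lesssim\max_ia^{\beta_i}$. Suppose that $\gamma\in\Gamma'\setminus\{1\}$ moves $gK$ by a small distance $\epsilon$.

The characteristic polynomial of $\Ad\gamma$ has integer coefficients, and its roots have moduli $1+O(\epsilon)$. There are only finitely many monic integer polynomials of this degree with bounded roots. So, for small $\epsilon$, the roots have modulus one. They are then roots of unity, and by neatness they equal $1$. Hence $u=\Ad(g^{-1}\gamma g)$ is unipotent and different from $1$. Write $g^{-1}\gamma g=k\exp Z_0$, with $Z_0\in\fp$, $|Z_0|=\epsilon$. As $\tr u=\dim G$, the Hilbert--Schmidt norm satisfies
\[
|u-1|^2=|u|^2-\dim G=\tr e^{2\ad Z_0}-\dim G\lesssim\epsilon^2.
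\]
So $u=e^{\ad Z}$ with $Z$ nilpotent and $|Z|\lesssim\epsilon$. The vector $\Ad(g_1)Z$ is the logarithm of $\Ad(\gamma_0^{-1}\gamma\gamma_0)$, and so it is non-zero and rational, with bounded denominator. It follows that $1\lesssim\epsilon\max_ia^{\beta_i}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
We lift $\phi$ to $\Gamma'\backslash G$, and write $|\mathcal D\phi|^2=\sum|Z\phi|^2$, the sum being over an orthonormal basis of $\fg$. Then $\int|\mathcal D\phi|^2\lesssim\|\nabla\phi\|^2+\|\phi\|^2\lesssim\la^2$.

The set $M\setminus M(H)$ is covered by the images of the sets $\gamma_0\mathfrak S_\alpha$, where $\gamma_0\in F$ and $\mathfrak S_\alpha$ is the part of the Siegel set on which $a^\alpha>H$. For each $g$, the function $u\mapsto\phi(\gamma_0ug)$ has mean zero on a fixed compact quotient of $U_\alpha$. Let $\omega_\alpha\subset U_\alpha$ be a compact set which covers this quotient. The derivative of the function along $Z\in\operatorname{Lie}U_\alpha$ is $((\Ad(g^{-1})Z)\phi)(\gamma_0ug)$. For $g\in\omega_\alpha^{-1}\mathfrak S_\alpha$ we have $|\Ad(g^{-1})Z|\lesssim|Z|/H$, because every root in $U_\alpha$ contains $\alpha$. The Poincar\'e inequality on the compact quotient gives
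\[
\int_{\omega_\alpha}|\phi(\gamma_0ug)|^2\,du\lesssim H^{-2}\int_{\omega_\alpha}|\mathcal D\phi(\gamma_0ug)|^2\,du.
\]
Integrate over $g\in\omega_\alpha^{-1}\mathfrak S_\alpha$. The left-hand side becomes at least $\vol(\omega_\alpha)\int_{\gamma_0\mathfrak S_\alpha}|\phi|^2$. On the right-hand side, $ug$ stays in a fixed Siegel set, and the Siegel property gives the bound $O(H^{-2}\la^2)$.
\end{proof}

\subsection{Uniformity of the Satake transform}

\begin{proof}[Proof of Lemma \ref{lem:satake}]
Let $\rho$ be the half sum of the positive absolute roots. By the Cartan decomposition, $\cH_p$ has an orthogonal basis of functions $f_\mu$, indexed by those dominant cocharacters $\mu$ for which the preimage of $K_p\mu(p)K_p$ supports a non-zero element. We normalise $f_\mu$ to have modulus $p^{-\langle\rho,\mu\rangle}$ on this set.

The function $|f_\mu|$ belongs to the ordinary spherical Hecke algebra of $\bG(\Q_p)$, for which the following facts are classical \cite{Mac}. The volume of $K_p\mu(p)K_p$ is $\asymp p^{2\langle\rho,\mu\rangle}$. Among the dominant cocharacters, $\cS|f_\mu|$ is supported on those below $\mu$. Its values are given by polynomials in $1/p$ which do not depend on $p$. Finally, its value at $\mu$ is $1$ and comes from a single coset of $K_p$.

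Thus $\|f_\mu\|_2\asymp1$. Also $|\cS f_\mu|\le\cS|f_\mu|$, with equality at $\mu$. Fix a finite set of dominant cocharacters which is closed downwards and whose $W$-orbits contain the supports of the elements of $\mathcal V$. On the span of the corresponding $f_\mu$, the matrix of $\cS$ is triangular, with bounded entries and with diagonal entries of modulus one. So this matrix and its inverse are bounded uniformly in $p$, and $\Phi_p$ belongs to this span for $\Phi\in\mathcal V$. Both assertions follow.
\end{proof}

\subsection{The Tauberian argument}

\begin{proof}[Proof of Theorem \ref{thm:taub}]
Choose an even $\varrho\in\mathcal S(\R)$, with $\varrho\ge0$, $\varrho>0$ on $[-1,1]$, $\int\varrho=1$, and with Fourier transform supported in $(-1,1)$. Put $\varrho_r(\xi)=r\varrho(r\xi)$. By ii), $\varrho_r*\nu=\varrho_r*\nu_0$. By i), the measure $\nu'=\nu_0$ satisfies
\begin{equation}
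\label{eq:window}
\nu'([\xi-1/r,\xi+1/r])\lesssim r^{-1}(|\xi|+1/r)^{d-1},\qquad\xi\in\R.
\end{equation}
Hence $\varrho_r*\nu_0(\xi)\lesssim(|\xi|+1/r)^{d-1}$, and by positivity \eqref{eq:window} holds for $\nu'=\nu$ as well.

Let $\chi$ be the characteristic function of $[-\la,\la]$. Then
\[
|\chi(\xi)-\varrho_r*\chi(\xi)|\lesssim\big(1+r\,\big||\xi|-\la\big|\big)^{-d-1}.
\]
For $\la\ge1/r$, \eqref{eq:window} shows that the integral of this function against either measure is $O(r^{-1}\la^{d-1})$. The function $\varrho_r*\chi$ has the same integral against $\nu$ and $\nu_0$, so i) gives the result.
\end{proof}

\end{document}
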